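\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\X}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
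\newcommand{\cO}{\mathcal O}
\newcommand{\bH}{\mathbf H}

\title{K-stability of bundles with semisimple structure group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Yau--Tian--Donaldson correspondence for every flag bundle over a
curve and every polarisation. This follows from a theorem about bundles with
semisimple structure group and arbitrary projective fibre: the total space has a
K\"ahler metric of constant scalar curvature if and only if the fibre has one and
the principal bundle is polystable. We also characterise the flag bundles which
carry an extremal metric. Over a base of any dimension, unstable principal bundles
give K-unstable varieties for adiabatic polarisations.

Finally, in genus zero and one we show that the projectivisation of a direct sum of
stable bundles, of any rank, has an extremal metric in every K\"ahler class.
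\end{abstract}

\section{Introduction}

\subsection{Introduction}

A polystable vector bundle on a Riemann surface is projectively flat. Each of its
flag bundles therefore carries a constant scalar curvature K\"ahler (cscK) metric
which is locally a product. A folklore conjecture, recorded in Isopoussu's thesis
\cite{Is}, predicts that the stability of a bundle governs the K-stability of the
manifolds associated to it. We prove this over curves, for every semisimple
structure group and every projective fibre.

The obvious test configuration degenerates an unstable bundle to its graded object.
For a general fibre its Donaldson--Futaki invariant has no evident sign. We compare
it with a second degeneration, which filters sections by the squared length
$|\lambda|^2$ of their highest weight. The first invariant involves the Casimir
eigenvalue $|\lambda|^2+(\lambda,2\rho)$. In a suitable positive combination of the
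two invariants the unknown terms cancel, and what remains is negative. So one of
the two degenerations destabilises.

Section~\ref{s:prelim} contains preliminaries and Section~\ref{s:weights} the
representation theory. Destabilising test configurations are constructed in
Section~\ref{s:K}, and canonical metrics are studied in Sections~\ref{s:unif} and
\ref{s:proj}.

\subsection{Background}

For projective bundles, the work of Ross and Thomas, of Apostolov, Calderbank,
Gauduchon and T\o nnesen-Friedman, and of Apostolov and Keller gives the following.

\begin{theorem}[\cite{RT,ACGT,AK}]\label{t:known}
Let $E$ be a vector bundle on a curve. A polarisation of $\PP E$ is cscK if and
only if it is K-polystable, if and only if $E$ is polystable. Some K\"ahler class
is extremal if and only if $E$ is a direct sum of stable bundles.
\end{theorem}

See \cite{BMY} for K-semistability. Jubert and Yin \cite{JY} described the extremal
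classes of $\PP E$ by a condition on a polytope. Jubert \cite{Ju} deduced, with
computer assistance, that every class is extremal when $E$ is a sum of stable
bundles, has rank $4$, and the genus is at most one. In higher genus there are
non-extremal classes already on ruled surfaces \cite{Sz1}.

Isopoussu \cite[Theorems A and B]{Is} treated flag bundles with the polarisation
$\mathcal L_\lambda(A)$ given by a partition $\lambda$ and a line bundle $A$ on the
base. He showed that an unstable $E$ gives a K-unstable flag bundle, over a curve
when $E$ and $A$ are ample, and over any base for adiabatic polarisations. Both
results assume that $\lambda$ has at most four rows or is proportional to the
canonical partition. Under these hypotheses he states the Yau--Tian--Donaldson
correspondence for simple bundles in genus at least two.

For other fibres, existence results for adiabatic polarisations are due to Dervan
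and Sektnan \cite{DS} and McCarthy \cite{Mc}. Bundles with abelian structure group
are studied in \cite{AJL}, and products in \cite{AH}. The general correspondence
between cscK metrics and uniform K-stability (see \cite{Tr} and its references)
does not by itself decide which bundles are cscK.

\subsection{Notation and conventions}

\begin{itemize}
\item $C$ is a smooth complex projective curve of genus $g\ge0$.
\item $G$ is a connected semisimple group with maximal compact subgroup $K$, Weyl
group $W$ and simple factors $\fg=\bigoplus\fg_j$.
\item $\ft$ is the real span of the cocharacters of a maximal torus. We identify it
with its dual by a positive rational invariant form, equal to the trace form on
factors $\mathfrak{sl}_r$. The components of $\xi\in\ft$ are $\xi_j$.
\item $V_\lambda$ is the irreducible representation with highest weight $\lambda$,
and $2\rho$ is the sum of the positive roots.
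\item $P$ is a principal $G$-bundle, $P(V)$ is the vector bundle associated to a
representation $V$, and $\Ad P$ is the adjoint group scheme.
\item $(Y,H)$ is a normal polarised variety of dimension $n$ with a linearised
$G$-action. The action on $Y$ has finite kernel.
\item $\pi\colon X=P\times_GY\to C$ is the associated bundle, and $\cH$ is the line
bundle induced by $H$. We put $L=\cH(A)=\cH\otimes\pi^*A$ and $c=\deg A$, and assume
that $L$ is ample.
\item Polarisations may be replaced by powers. The integer $k$ is large and
sufficiently divisible.
\end{itemize}

\subsection{Statements of results}

\begin{definition}
We say that $P$ is \emph{Yang--Mills} if it has a stable reduction to a Levi
subgroup. For the projective frame bundle of a vector bundle $E$ this means that $E$
is a direct sum of stable bundles.
\end{definition}

Statements marked $*$ use the recent preprints \cite{Tr,TZ} or \cite{Ju,JY}, through
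Theorems~\ref{t:TZ} and \ref{t:Ju}. The other statements are independent of them.

\begin{mainthm}[Section~\ref{s:flag}]\label{A}
Let $Y$ be a flag variety of $G$. For example, $X$ may be any flag bundle of any
vector bundle on $C$.
\begin{enumerate}[(i)]
\item A given K\"ahler class on $X$ is cscK if and only if $P$ is polystable.
\item A given polarisation of $X$ is K-polystable if and only if $P$ is polystable,
and K-semistable if and only if $P$ is semistable.
\item $X$ has an extremal metric if and only if $P$ is Yang--Mills.
\end{enumerate}
\end{mainthm}

\begin{mainthm}[Sections~\ref{s:curve} and \ref{s:csck}]\label{B}
Let $(Y,H)$ be arbitrary.
\begin{enumerate}[(i)]
\item If $(X,L)$ is K-semistable, then $P$ is semistable. If $(X,L)$ is
K-polystable, then $P$ is polystable.
\item For smooth $Y$, the pair $(X,L)$ is cscK if and only if $P$ is polystable and
$(Y,H)$ is cscK.
\item$\!\!^*$ For smooth $Y$, the pair $(X,L)$ is K-semistable if and only if $P$ is
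semistable and $(Y,H)$ is K-semistable.
\end{enumerate}
\end{mainthm}

\begin{mainthm}[Sections~\ref{s:curve} and \ref{s:ext}]\label{C}
\begin{enumerate}[(i)]
\item If $(X,L)$ is K-polystable relative to a maximal torus, and in particular if
it is extremal, then $P$ is Yang--Mills.
\item If $P$ is Yang--Mills and $(Y,H)$ is smooth and extremal, then $(X,\cH(A))$
is extremal for $\deg A\gg0$.
\end{enumerate}
\end{mainthm}

Polystability remains necessary if we drop both local triviality and the special
form of the polarisation. A \emph{$P$-variety} is a normal projective variety $X$
with a surjection $\pi\colon X\to C$ with connected fibres, together with an action
of $\Ad P$ over $C$ which has finite kernel on the general fibre.

\begin{mainthm}[Section~\ref{s:family}]\label{D}
Let $L$ be any ample line bundle on a smooth $P$-variety $X$.
\begin{enumerate}[(i)]
\item If $(X,L)$ is cscK, then $P$ is polystable.
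\item$\!\!^*$ If $(X,L)$ is K-semistable (K-polystable), then $P$ is semistable
(polystable).
\end{enumerate}
\end{mainthm}

\begin{mainthm}[Section~\ref{s:base}]\label{E}
Let $P$ be a slope unstable $G$-bundle on a smooth polarised variety $(B,A)$ of any
dimension. For every $(Y,H)$, the pair $(P\times_GY,\cH(A^m))$ is K-unstable for
$m\gg0$.
\end{mainthm}

\begin{mainthm}[Section~\ref{s:proj}]\label{F}
$\!\!^*$ If $g\le1$ and $E$ is a direct sum of stable bundles, then every K\"ahler
class on $\PP E$ is extremal.
\end{mainthm}

\begin{remark}
Theorem~\ref{B} fails for reductive groups. The threefold $\PP(\cO\oplus\cO(1,-1))$
over $\PP^1\times\PP^1$ is K\"ahler--Einstein \cite{KS}. It is also a bundle over
$\PP^1$ with structure group $\mathbb G_m$, whose fibre $\mathbb F_1$ is not cscK.
Theorem~\ref{F} fails for the fibre $\PP^1\times\PP^1$ (Example~\ref{e:bott}).
\end{remark}

\section{Preliminaries}\label{s:prelim}

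This section collects the results that we quote, and proves two lemmas.

\subsection{Stability of principal bundles}\label{s:bundles}

Let $P_M$ be a reduction of $P$ to a Levi subgroup $M$, possibly $G$ itself. Let $S$
be the connected centre of $M$, and $\fs=\bigoplus\fs_j\subset\ft$ the corresponding
subspace. The \emph{slope} of $P_M$ is the element $\bar\mu\in\fs$ such that
\[
\deg P_M(V)=\sum_x(x,\bar\mu)
\]
for every representation $V$ of $M$, where $x$ runs over the weights of $V$ with
multiplicity.

A cocharacter $\xi$ defines a parabolic subgroup $Q(\xi)\subset M$, whose Lie
algebra is the sum of the nonnegative weight spaces, and its Levi quotient $M(\xi)$.
A reduction of $P_M$ to $Q(\xi)$ induces an $M(\xi)$-bundle. It also filters $P(V)$
by the subbundles spanned by the weights with $(x,\xi)\ge s$. We call this the
\emph{$\xi$-filtration}. The bundle $P_M$ is semistable (stable) if, for every such
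reduction with $0\ne\xi\perp\fs$, the slope $\mu$ of the $M(\xi)$-bundle satisfies
$(\xi,\mu)\le0$ (respectively $<0$).

We use the following standard facts \cite{Ra,RR,AB,BBN}.
\begin{itemize}
\item If $P_M$ is semistable (stable) and $V$ is irreducible, then $P_M(V)$ is
semistable (polystable).
\item If $P_M$ is not stable, it has a reduction to some $Q(\xi)$ with
$0\neq\xi\perp\fs$ whose $M(\xi)$-bundle is semistable of slope
\begin{equation}\label{eq:mu}
\mu=\bar\mu+\epsilon\xi,\qquad\epsilon\ge0 .
\end{equation}
If $P_M$ is unstable, this is the Harder--Narasimhan (HN) reduction and
$\epsilon>0$. Otherwise it is a degree zero reduction to a maximal parabolic
subgroup and $\epsilon=0$.
\item A stable $P_M$ has a unitary connection with constant central curvature
$\bar\mu$. The bundle $P$ is polystable if and only if it has a stable Levi
reduction of slope zero, if and only if it comes from a homomorphism
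$\pi_1(C)\to K$. A semistable $P$ degenerates isotrivially to a polystable bundle.
\item A maximal torus of $\Aut P$ determines a \emph{Krull--Schmidt reduction}
$P_M$. For it, $S$ is that torus, and $P_M$ has no reduction to a proper Levi
subgroup of $M$.
\end{itemize}
In the situation of \eqref{eq:mu}, the $\xi$-filtration of each $S$-weight summand
of $P(V)$ has semistable quotients with nonincreasing slopes. So the numbers
$(x,\mu)$ are the HN slopes both of $P(V)$ and of its graded bundle. In particular
$\mu=0$ if $P$ is semistable.

\begin{lemma}\label{l:split}
Suppose that the Krull--Schmidt reduction $P_M$ is not stable, and choose $\xi$ as
in \eqref{eq:mu}. Let $\mathcal V=\bigoplus P(V_\lambda)\otimes\cE_\lambda$ be a
vector bundle on which $P(\fg)$ acts faithfully. Then the $\xi$-filtration of
$\mathcal V$ does not split.

Consequently, for $V$ faithful on $\fg$, a bundle $P$ is Yang--Mills if and only if
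$P(V)$ is a direct sum of stable bundles.
\end{lemma}

\begin{proof}
A splitting gives an endomorphism of $\mathcal V$ which, in local frames of the
$Q(\xi)$-bundle, is $\xi$ plus terms of positive weight. Project it to
$P_M(\mathfrak m)$ using the trace form. The projection is equivariant, so the
result takes values in
$\xi+\mathfrak m_{>0}=\Ad(Q(\xi))\xi\cong Q(\xi)/M(\xi)$. This is a reduction of
$P_M$ to $M(\xi)$, a contradiction.

If $P(V)$ is a sum of stable bundles, so is each of its $S$-weight summands. Were
$P_M$ not stable, the $\xi$-filtration of such a summand would be either its HN
filtration, or a filtration of a polystable bundle by subbundles of the same slope.
Both split, so $P_M$ is stable. The converse is the first fact above.
\end{proof}

\subsection{Filtrations and K-stability}

Let $(X,L)$ be a normal polarised variety of dimension $d$, and put
$h_k=h^0(X,L^k)$. Filtrations of the section ring are increasing and multiplicative.
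Their levels $e_1,\dots,e_{h_k}$ in degree $k$ are rational, with
$|e_i|\le\Lambda k$ for some $\Lambda$. The mean level
\[
m_k=\frac1{kh_k}\sum_ie_i
\]
has a limit $m_\infty$ \cite{BC}. Test configurations correspond to finitely
generated integral filtrations \cite{Sz2}, and the Donaldson--Futaki invariant is
\[
\DF=\lim k(m_k-m_\infty).
\]

Let $T\subset\Aut(X,L)$ be a torus which contains the scalars and preserves the
filtration. Choose an adapted basis of eigenvectors with weights $\tau_i$, and write
$\sum e_i/k=b_0k^d+b_1k^{d-1}+\cdots$. Up to a positive factor, the relative
invariant of \cite{Sz1} is
\begin{equation}\label{eq:DFT}
\DF_T=b_1-\lim k^{-d}\sum_i\frac{e_i}k\,\ell\Big(\frac{\tau_i}k\Big).
\end{equation}
Here $\ell$ is the linear function for which $\DF_T$ vanishes on the product
configurations coming from $T$. If $T$ consists of the scalars, then $\DF_T$ is a
positive multiple of $\DF$.

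The pair is \emph{K-semistable} if $\DF\ge0$ for all test configurations. It is
\emph{K-polystable} if moreover every normal test configuration with $\DF=0$ is a
product. The notions relative to $T$ use $\DF_T$ and $T$-invariant configurations.

For smooth $X$, call $(X,L)$ \emph{almost cscK} if
$\inf_\omega\int_X|\Scal(\omega)-\overline{\Scal}|\,\omega^d=0$, where $\omega$ runs
over the K\"ahler forms in $c_1(L)$. The next lemma is a variant of Donaldson's
lower bound \cite{Do}; see also \cite{Sz2}.

\begin{lemma}\label{l:don}
If $(X,L)$ is almost cscK, then $\liminf k(m_k-m_\infty)\ge0$ for every filtration.
In particular $(X,L)$ is K-semistable.
\end{lemma}

\begin{proof}
Fix $\omega$ and normalise all volume forms to have mass one. Let $s_i$ be an
$L^2$-orthonormal basis of $H^0(X,L^k)$ adapted to the filtration. Put
\[
\varphi_t=\frac1k\log\sum e^{-te_i}|s_i|^2,\qquad
u_k=\frac{\sum e_i|s_i|^2}{k\sum|s_i|^2},
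\]
so that $|u_k|\le\Lambda$. The Monge--Amp\`ere energy of $\varphi_t$ is convex in
$t$, with initial slope $-\int u_k\,\omega_{\varphi_0}^d$. Its slope at infinity is
$-m'_\infty$, where $m'_\infty$ belongs to the filtration generated in degree $k$
\cite{Do,BHJ}. That filtration is contained in the given one, so
\[
\int u_k\,\omega_{\varphi_0}^d\ge m_\infty'\ge m_\infty .
\]
The Bergman expansion gives, in $C^2$ and with a universal constant $\kappa_0$,
\[
h_k^{-1}\sum|s_i|^2=1+\kappa_0k^{-1}(\Scal(\omega)-\overline{\Scal})+O(k^{-2}).
\]
Hence $\omega_{\varphi_0}=\omega+O(k^{-2})$ and
\[
m_k=h_k^{-1}\int u_k\sum|s_i|^2\omega^d
\ge m_\infty-\frac{\kappa_0\Lambda}k\int|\Scal(\omega)-\overline{\Scal}|\,\omega^d
+O(k^{-2}).
\]
Let $k\to\infty$ and then take the infimum over $\omega$.
\end{proof}

\subsection{Canonical metrics}

A cscK polarisation is K-polystable \cite{BDL}. An extremal one is K-polystable
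relative to a maximal torus \cite{SS,AJL}. Extremal classes form an open subset of
the K\"ahler cone \cite{LS}. We also need Chen's continuity path on a compact
K\"ahler manifold with K\"ahler form $\omega$ and dimension $d$:
\begin{equation}\label{eq:path}
t\big(\Scal(\omega_\varphi)-\overline{\Scal}\big)
=(1-t)\big(\tr_{\omega_\varphi}\omega-d\big),\qquad0\le t\le1.
\end{equation}
Let $\mathcal M$ be the K-energy and let $\mathcal J=I-J\ge0$ be Aubin's functional.

\begin{theorem}[\cite{Ch,Ha,BB,CC}]\label{t:path}
The set of $t\in[0,1)$ for which \eqref{eq:path} is solvable is open and contains
$0$. A solution minimises $t\mathcal M+(1-t)\mathcal J$, and for $t<1$ it is unique
up to a constant. If there are solutions with uniformly bounded entropy at
$t_i\to t>0$, then there is a solution at $t$.
\end{theorem}

\begin{theorem}[\cite{Tr,TZ,CC}]\label{t:TZ}
A smooth K-semistable polarised variety is almost cscK. If $G$ acts on a smooth
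polarised variety, then K-semistability can be checked on $G$-equivariant test
configurations.
\end{theorem}

For the first assertion, K-semistability implies geodesic semistability by
\cite[Corollary 2.3]{TZ}, which rests on \cite{Tr}. By \cite{CC}, \eqref{eq:path} is
then solvable for all $t<1$. A solution has mean value of
$|\Scal-\overline{\Scal}|$ at most $2d(1-t)/t$. The second assertion is
\cite[Section 5]{TZ}.

\section{Formulae for the weights of a representation}\label{s:weights}

This section replaces the Chern character formula of \cite[Theorem C]{Is} by
formulae which hold for all highest weights, and sums them over the coordinate ring
of the fibre.

\subsection{Moments of weights}

Define
\[
N_j(\lambda)=\frac{|\lambda_j|^2}{\dim\fg_j},\qquad
\Theta_j(\lambda)=\frac{(\lambda_j,2\rho_j)}{\dim\fg_j},\qquad
\Gamma_j(\lambda)=\frac{2r\tr\lambda_j^3}{(r^2-1)(r^2-4)}.
\]
The last formula is for $\fg_j=\mathfrak{sl}_r$ with $r\ge3$. We call such a factor
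\emph{cubic}, and put $\Gamma_j=0$ for the other factors. Let
$\langle\cdot\rangle_\lambda$ denote the average over the weights $x$ of
$V_\lambda$. The following lemma is classical.

\begin{lemma}\label{l:mom}
For $\xi,\eta,\zeta\in\ft$ we have $\langle(x,\xi)\rangle_\lambda=0$ and
\begin{align*}
\langle(x,\xi)(x,\eta)\rangle_\lambda
&=\sum_j\big(N_j(\lambda)+\Theta_j(\lambda)\big)(\xi_j,\eta_j),\\
\langle(x,\xi)(x,\eta)(x,\zeta)\rangle_\lambda
&=\sum_j\Gamma_j(\lambda+\rho)\tr(\xi_j\eta_j\zeta_j).
\end{align*}
\end{lemma}

\begin{proof}
Put $\Phi(\lambda,\xi)=\int_Ke^{(u\lambda,\xi)}du$. Kirillov's character formula
\cite{Ki} reads
$\langle e^{(x,\xi)}\rangle_\lambda=\Phi(\lambda+\rho,\xi)/\Phi(\rho,\xi)$.
The function $\Phi$ is a product over the simple factors, and its Taylor
coefficients are invariant in both variables. Only the cubic factors have an
invariant cubic form, and it is unique up to scale. Therefore
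\begin{equation}\label{eq:Phi}
\Phi(\lambda,\xi)=1+\frac12\sum N_j(\lambda)|\xi_j|^2
+\frac16\sum\Gamma_j(\lambda)\tr\xi_j^3+\cdots .
\end{equation}
The quadratic coefficient is found by taking a trace. For the cubic one take
$\lambda=(1,0,\dots,0)-\frac1r(1,\dots,1)$, so that $\tr\lambda^3=(r-1)(r-2)/r^2$.
The orbit measure projects to the uniform measure on a simplex, whose third moment
is $2\tr\xi^3/(r(r+1)(r+2))$. Finally $N_j(\lambda+\rho)-N_j(\rho)=
N_j(\lambda)+\Theta_j(\lambda)$ and $\Gamma_j(\rho)=0$.
\end{proof}

Put
\[
\delta(\lambda,\mu)=\max_{w\in W}-(w\lambda,\mu)=\sum_j\delta(\lambda_j,\mu_j).
\]
Each summand is nonnegative. The next lemma is proved in the Appendix.

\begin{lemma}\label{l:ineq}
Let $\fg$ be simple, let $\lambda\in\ft$ be dominant, let $\mu\in\ft$, and put
$\delta=\delta(\lambda,\mu)$.
\begin{enumerate}[(a)]
\item If $\mu\ne0$ is integral on the roots, then
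$N(\lambda)\le\delta\,\Theta(\lambda)$.
\item If $\fg$ is not cubic, then $N(\lambda)|\mu|^2\le\delta^2$.
\item If $\fg=\mathfrak{sl}_r$ is cubic, then
$N(\lambda)|\mu|^2\le\frac{r-1}{r+1}\delta^2$, and
$\Gamma(\lambda)m\ge-\frac2{r+2}\,\delta N(\lambda)$ for every eigenvalue $m$ of
$\mu$.
\end{enumerate}
\end{lemma}

\subsection{The coordinate ring of the fibre}

Let $R_k=H^0(Y,H^k)$ and let $U\subset G$ be a maximal unipotent subgroup. We may
assume that $R$ and $R^U$ are generated in degree one. Let $Z\subset\Aut(Y,H)$ be a
torus which contains the scalars and commutes with $G$. Write $R_{k,\lambda,z}$ for
the isotypic components of $G\times Z$, and put
\[
\Sigma_k(f)=\sum_{\lambda,z}f(\lambda/k,z/k)\dim R_{k,\lambda,z}.
\]
All the points $(\lambda/k,z/k)$ lie in a fixed polytope. Let $\|f\|$ be the sum of
the supremum norm and the Lipschitz constant on this polytope.

\begin{lemma}\label{l:nu}
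There is a finite positive measure $\nu$ such that
$|\Sigma_k(f)-k^n\nu(f)|\le\mathrm{const}\cdot k^{n-1}\|f\|$, with a constant
independent of $f$ and $k$. Moreover $\nu(N_j)>0$ and $\nu(\Theta_j)>0$ for all $j$.
\end{lemma}

\begin{proof}
Generate $R^U$ by weight vectors of degree one and choose a monomial order. The
standard monomials form a basis of $R^U$. Their exponents form a finite disjoint
union of sets $a+\mathbb N^I$ (a Stanley decomposition). On such a set, Weyl's
formula expresses $\dim V_\lambda$ as a polynomial in the exponents with nonnegative
coefficients, of degree $q$ say. Let $D$ be its top degree part. If $I$ is not
empty, the contribution of this set to $\Sigma_k(f)$ is a Riemann sum over the
standard simplex. It equals
\[
k^{|I|-1+q}\Big(\int fD+O(k^{-1})\|f\|\Big),
\]
where $f$ is pulled back by the linear weight map. Taking $f=1$ shows that
$|I|-1+q\le n$, and the estimate follows.

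Since $\fg_j$ acts nontrivially, some $s\in R_1^U$ has a weight $\lambda'$ with
$\lambda'_j\ne0$. Multiplication by $s^k$ embeds $R^U_k$ in $R^U_{2k}$, and
$\dim V_{\lambda+k\lambda'}\ge\dim V_\lambda$. So
$\Sigma_{2k}(\Theta_j)\ge\frac12\Theta_j(\lambda')\dim R_k$, and similarly for
$N_j$.
\end{proof}

A \emph{test function} is a $W$-invariant, convex, rational piecewise linear
function $f(\lambda)$. After scaling $f$ to clear denominators, give
$R_{k,\lambda,z}$ the level $kf(\lambda/k)$. This construction is familiar from
reductive varieties \cite{AlK}.

The filtration is multiplicative, since the highest weights of
$V_\lambda\otimes V_{\lambda'}$ lie in the convex hull of $W(\lambda+\lambda')$. The
$U$-invariants of its Rees algebra form the part of $R^U[t,t^{-1}]$ with
multidegrees in a rational polyhedral cone. They are finitely generated, and hence
so is the Rees algebra. We obtain a test configuration for $(Y,H)$. In particular
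the limit
\[
\nu'(f)=\lim k^{1-n}\big(\Sigma_k(f)-k^n\nu(f)\big)
\]
exists, and the Donaldson--Futaki invariant is
\[
\DF_Y(f)=\frac{\nu'(f)\nu(1)-\nu(f)\nu'(1)}{\nu(1)^2}.
\]

The function $N_j$ is a limit of test functions in the norm $\|\cdot\|$: take the
maximum of its tangent planes at the points of a fine $W$-invariant rational net. By
Lemma~\ref{l:nu}, \emph{the limit $\nu'(N_j)$ exists, and $\nu'(f)\to\nu'(N_j)$
along this approximation.}

\section{K-stability of associated bundles}\label{s:K}

In this section we prove Theorems~\ref{B}(i), \ref{C}(i), \ref{D} and \ref{E}.

\subsection{Simple test configurations}\label{s:simple}

Let $L$ be an ample line bundle on a $P$-variety $X$. The bundle $P$ is Zariski
locally trivial. Over a trivialising open set, a power of $L$ has a
$G$-linearisation, which is unique because $G$ has no characters. These
linearisations glue, so we may assume that $\Ad P$ acts on $L$. Then
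\begin{equation}\label{eq:dec}
\pi_*L^k=\bigoplus_\lambda P(V_\lambda)\otimes\cE_{k,\lambda}
\end{equation}
for vector bundles $\cE_{k,\lambda}$ on $C$.

We may also assume that $\pi_*L$ is ample and generates $\bigoplus\pi_*L^k$. Thus
$|\lambda|=O(k)$ in \eqref{eq:dec}, and for some $\epsilon_0>0$
\begin{equation}\label{eq:pos}
\text{every HN slope of $\pi_*L^k$ is at least $\epsilon_0k$.}
\end{equation}
All the filtrations of $\pi_*L^k$ below have graded bundles with the same HN slopes
as $\pi_*L^k$. For large $k$ their steps and quotients are therefore globally
generated with no $H^1$, and Riemann--Roch on $C$ counts the sections of each level.

\begin{lemma}\label{l:xi}
Let $P_M$ be a Levi reduction which is not stable, and choose $\xi$ as in
\eqref{eq:mu}. The $\xi$-filtration, with levels $-(x,\xi)$, defines a normal test
configuration $\X_\xi$ for $(X,L)$.
\begin{enumerate}[(a)]
\item If $g\ge1$ and $P_M$ is the Krull--Schmidt reduction, then $\X_\xi$ is not a
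product.
\item If $P$ is semistable, then $\DF(\X_\xi)=0$.
\end{enumerate}
Consequently, if $P$ is semistable and $(X,L)$ is K-polystable, then $P$ is
polystable.
\end{lemma}

\begin{proof}
Locally over $C$ the filtration comes from a $\mathbb G_m$-action. So the relative
Proj of its Rees algebra is locally isomorphic to $X\times\mathbb A^1$, and is
normal. The central fibre embeds in the projectivisation of the graded bundle of
$\pi_*L$. This bundle has positive HN slopes, so it is ample.

(a) If $g\ge1$, a one-parameter subgroup of $\Aut(X,L)$ preserves each fibre of
$\pi$, and hence grades $\pi_*L^k$. If it induced $\X_\xi$, then by global generation
this grading would split the $\xi$-filtration. This contradicts
Lemma~\ref{l:split}.

(b) Here $\mu=0$. The sum of the levels is then a combination of the averages
$\langle(x,\xi)\rangle_\lambda$, which vanish.

For $g\ge1$ the last assertion follows from (a) and (b). On $\PP^1$ a semistable
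$G$-bundle is trivial.
\end{proof}

For an associated bundle we have $\pi_*L^k=P(R_k)\otimes A^k$, and there is a second
construction. A $G$-equivariant test configuration for $(Y,H)$ filters this bundle,
and the graded bundle is isomorphic to $\pi_*L^k$, which is ample. So it induces a
test configuration for $(X,L)$. A representation $V$ contributes $(ck+1-g)\dim V$
sections. Hence \emph{the two test configurations have the same mean levels and the
same Donaldson--Futaki invariant.} We write $\X_f$ for the configuration induced by
a test function $f$.

\subsection{Bundles over a curve}\label{s:curve}

Let $X=P\times_GY$ and $L=\cH(A)$. Fix a Levi reduction $P_M$, and let
$T\subset\Aut(X,L)$ be the torus generated by $S$ and $Z$. Both $\X_\xi$ and $\X_f$
are $T$-invariant.

\begin{proposition}\label{p:key}
Assume that $g\ge1$ or $M=G$. If $(X,L)$ is K-semistable relative to $T$, then $P_M$
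is semistable.
\end{proposition}

\begin{proof}
Suppose that $P_M$ is unstable, so that $\epsilon>0$ in \eqref{eq:mu}. We show that
$\DF_T(\X_\xi)<0$. The element $\bar\mu$ is the average of $\mu$ under the Weyl group
of $M$. Together with \eqref{eq:pos} this gives
\begin{equation}\label{eq:cone}
\delta(\lambda,\bar\mu)\le\delta(\lambda,\mu)\le c-\epsilon_0
\quad\text{on the support of }\nu .
\end{equation}
Write the function in \eqref{eq:DFT} as $\ell=\psi(z)+(x,\chi)$ with $\chi\in\fs$.
Put
\[
a_j=\nu(N_j),\quad\gamma_j=\nu(\Gamma_j),\quad t_j=(\chi_j,\bar\mu_j),\quad
D_j=\nu'(N_j)+\nu(\Theta_j)-\nu(\psi N_j).
\]

\emph{Step 1: the configurations $\X_f$.} In Riemann--Roch, a weight $x$ of $R_k$
contributes $ck+(x,\bar\mu)+1-g$. By Lemma~\ref{l:mom},
\[
\DF_T(\X_f)=c\nu'(f)+(1-g)\nu(f)-c\nu(\psi f)-\sum_it_i\nu(N_if).
\]
This is nonnegative by assumption. Letting $f\to N_j$, we obtain
\begin{equation}\label{eq:D}
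cD_j\ge c\nu(\Theta_j)+(g-1)a_j+\sum_it_i\nu(N_iN_j).
\end{equation}

\emph{Step 2: the configuration $\X_\xi$.} Give the weight $x$ the level $(x,\eta)$,
and let it contribute $ck+(x,\zeta)+1-g$. By Lemma~\ref{l:mom},
\[
\sum e_i/k=\sum_j\big(k\Sigma_k(N_j)+\Sigma_k(\Theta_j)\big)(\eta_j,\zeta_j),
\]
and \eqref{eq:DFT} becomes
\[
F(\eta,\zeta)=\sum_j\Big(D_j(\eta_j,\zeta_j)-ca_j(\eta_j,\chi_j)
-\gamma_j\tr(\eta_j\chi_j\zeta_j)\Big).
\]
The definition of $\ell$ gives
\begin{equation}\label{eq:ell}
F(\eta,\bar\mu)=0\quad\text{for all }\eta\in\fs .
\end{equation}
In a cubic factor, $\fs_j$ consists of the traceless block scalar matrices, and each
block of $\xi_j$ is traceless. So $\xi\perp\fs$ implies $F(\xi,\bar\mu)=0$, and
\begin{equation}\label{eq:DFxi}
\DF_T(\X_\xi)=-F(\xi,\mu)
=-\epsilon\sum_j\Big(D_j|\xi_j|^2-\gamma_j\tr(\chi_j\xi_j^2)\Big).
\end{equation}

\emph{Step 3: the case $M=G$.} Here $\chi=0$, $t_i=0$ and $\mu=\epsilon\xi$. It
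suffices to show that $D_j>0$ whenever $\mu_j\ne0$. For $g\ge1$ this is immediate
from \eqref{eq:D} and Lemma~\ref{l:nu}. For $g=0$ the HN slopes of $P(\fg)$ are
integers, so $\mu$ is integral on the roots. Lemma~\ref{l:ineq}(a) and
\eqref{eq:cone} give
\[
cD_j\ge\nu(c\Theta_j-N_j)\ge\epsilon_0\nu(\Theta_j)>0 .
\]

\emph{Step 4: solving for $\chi$.} Now let $M$ be arbitrary and $g\ge1$. We claim
that $t_j=\theta_jD_j$, where
\begin{equation}\label{eq:theta}
\theta_j\ge0,\qquad
ca_j\theta_jN_j(\lambda)\le\delta(\lambda_j,\bar\mu_j)^2 .
\end{equation}
We also claim that if $\xi_j\ne0$, then the $j$th term of the sum in
\eqref{eq:DFxi} is a positive multiple of $D_j$.

If $\fg_j$ is not cubic, \eqref{eq:ell} says that $ca_j\chi_j=D_j\bar\mu_j$. Take
$\theta_j=|\bar\mu_j|^2/(ca_j)$ and apply Lemma~\ref{l:ineq}(b).

Let $\fg_j=\mathfrak{sl}_r$ be cubic. Drop the index $j$, and let $m^{(l)}$ and
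$\chi^{(l)}$ be the diagonal entries of $\bar\mu$ and $\chi$. Integrating
Lemma~\ref{l:ineq}(c) and using \eqref{eq:cone} gives
\[
q_l:=ca+\gamma m^{(l)}\ge\frac r{r+2}\,ca>0 .
\]
By \eqref{eq:ell}, the number $Dm^{(l)}-q_l\chi^{(l)}$ is independent of $l$. Since
$\tr\chi=0$, it follows that
\[
\chi^{(l)}=D\,\frac{m^{(l)}-m_*}{q_l},\qquad\text{where }
m_*=\frac{\sum m^{(l)}/q_l}{\sum1/q_l}.
\]
Therefore $t=\theta D$ with
\[
0\le\theta=\sum_l\frac{(m^{(l)}-m_*)^2}{q_l}\le\sum_l\frac{(m^{(l)})^2}{q_l}
\le\frac{r+2}r\,\frac{|\bar\mu|^2}{ca}.
\]
Since $(r+2)(r-1)<r(r+1)$, Lemma~\ref{l:ineq}(c) gives \eqref{eq:theta}. Moreover
$D-\gamma\chi^{(l)}=D(ca+\gamma m_*)/q_l$, and $ca+\gamma m_*$ is positive, being a
weighted mean of the $q_l$. This proves both claims.

\emph{Step 5: positivity of the $D_j$.} By \eqref{eq:theta} and \eqref{eq:cone}, on
the support of $\nu$ we have
\[
\sum_ia_i\theta_iN_i\le\frac{\delta(\lambda,\bar\mu)^2}c\le c .
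\]
Choose $j$ so that $u=D_j/a_j$ is minimal. If $u\le0$, then
\[
\sum_it_i\nu(N_iN_j)\ge u\,\nu\Big(N_j\sum_ia_i\theta_iN_i\Big)\ge uca_j=cD_j .
\]
This contradicts \eqref{eq:D}, because $c\nu(\Theta_j)+(g-1)a_j>0$. So every $D_j$
is positive, and \eqref{eq:DFxi} is negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(i)]
Apply Proposition~\ref{p:key} with $M=G$ and $Z$ the scalars, and then
Lemma~\ref{l:xi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}(i)]
On $\PP^1$ every bundle reduces to a torus and so is Yang--Mills. Let $g\ge1$. The
image of $G$ lies in a Levi factor of the linear algebraic group $\Aut^0(Y,H)$. Let
$G'$ be the derived group of this factor and $Z$ its connected centre. Extending the
structure group to $G'$ changes neither $(X,L)$ nor $P(R_1)$. By
Lemma~\ref{l:split} we may therefore assume that $G=G'$.

The connected linear group $\Aut^0(X,L)$ preserves each fibre, since $g\ge1$. Its
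Lie algebra is thus
\[
H^0(C,P(\mathfrak u))\oplus H^0(C,P(\fg))\oplus\operatorname{Lie}Z,
\]
where $\mathfrak u$ is the Lie algebra of the unipotent radical of $\Aut^0(Y,H)$.
The first summand is an ideal which acts nilpotently. So if $P_M$ is the
Krull--Schmidt reduction, then $T$ is a maximal torus.

By Proposition~\ref{p:key}, $P_M$ is semistable. If it were not stable, the
computation \eqref{eq:DFxi} with $\epsilon=0$ would give $\DF_T(\X_\xi)=0$. By
Lemma~\ref{l:xi}(a) this contradicts relative K-polystability.
\end{proof}

\subsection{Arbitrary families and polarisations}\label{s:family}

For a general $P$-variety we combine the two degenerations into one filtration. The
HN slopes of the bundles $\cE_{k,\lambda}$ take over the role of $ck$.

\begin{proof}[Proof of Theorem~\ref{D}]
By Lemma~\ref{l:xi}, and for (ii) also Theorem~\ref{t:TZ}, it suffices to show that
$(X,L)$ is not almost cscK when $P$ is unstable. Let $\mu\ne0$ be the slope of the
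HN reduction, and put
\[
\sigma=\sum_j|\mu_j|^2N_j,\qquad\vartheta=\sum_j|\mu_j|^2\Theta_j .
\]
Write $\mathcal V^{\ge s}$ for the HN subbundle of $\mathcal V$ whose slopes are at
least $s$. If $y$ is an HN slope of $\cE_{k,\lambda}$, then \eqref{eq:pos} gives
\begin{equation}\label{eq:y}
y\ge\delta(\lambda,\mu)+\epsilon_0k .
\end{equation}
Filter \eqref{eq:dec} by
\[
F_e=\sum_{\substack{\lambda,\ s,\ y>0\\ \sigma(\lambda)/y-s\,\le\,e}}
P(V_\lambda)^{\ge s}\otimes\cE_{k,\lambda}^{\ge y}.
\]
The levels are $O(k)$ by \eqref{eq:y}.

Multiplication is equivariant, so it is built from $G$-maps
$V_\lambda\otimes V_{\lambda'}\to V_\tau$ and bundle maps
$\cE_{k,\lambda}\otimes\cE_{k',\lambda'}\to\cE_{k+k',\tau}$. HN filtrations are
compatible with tensor products and with bundle maps. So the product of the terms
$(\lambda,s,y)$ and $(\lambda',s',y')$ lies in a sum of terms $(\tau,s+s',y+y')$,
with $\tau$ in the convex hull of $W(\lambda+\lambda')$. By Cauchy--Schwarz,
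\[
\frac{\sigma(\tau)}{y+y'}\le\frac{\sigma(\lambda+\lambda')}{y+y'}
\le\frac{\sigma(\lambda)}y+\frac{\sigma(\lambda')}{y'}.
\]
Thus the filtration is multiplicative.

Fix $\lambda$ and an HN quotient of $\cE_{k,\lambda}$ with slope $y$. The slopes
$s=(x,\mu)$ of $P(V_\lambda)$ have mean $0$ and mean square $\sigma+\vartheta$. The
contribution to $\sum e_i$ per unit rank is therefore
\[
\Big\langle\Big(\frac\sigma y-s\Big)(y+s+1-g)\Big\rangle_\lambda
=-\vartheta(\lambda)-(g-1)\frac{\sigma(\lambda)}y .
\]
This is $O(k)$, so $m_k=O(1/k)$ and $m_\infty=0$. It is also at most
$-\epsilon_1\vartheta(\lambda)$ for a constant $\epsilon_1>0$. That is clear for
$g\ge1$. For $g=0$, Lemma~\ref{l:ineq}(a) gives
$\sigma\le\delta(\lambda,\mu)\vartheta$, and we use \eqref{eq:y} together with
$\delta(\lambda,\mu)=O(k)$.

Hence $\sum e_i\le-\epsilon_1k\,\Sigma_k(\vartheta)$, where $\Sigma_k$ is formed on
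a general fibre. Since $\nu(\vartheta)>0$ by Lemma~\ref{l:nu}, we obtain
$\limsup km_k<0$. By Lemma~\ref{l:don}, $(X,L)$ is not almost cscK.
\end{proof}

\subsection{Bundles over a base of higher dimension}\label{s:base}

\begin{proof}[Proof of Theorem~\ref{E}]
Let $b=\dim B$, and take degrees with respect to $A$. A finitely generated
filtration of $\bigoplus P(R_k)$ by coherent subsheaves defines a test configuration
for $\cH(A^m)$ when $m\gg0$. Let $\mathcal G_{k,e}$ be its quotient of level $e$, and
put
\[
w_k=\sum_ee\operatorname{rank}\mathcal G_{k,e},\qquad
w_k'=\sum_ee\deg\mathcal G_{k,e}.
\]
Since $\deg P(R_k)=0$, Riemann--Roch gives
\begin{align*}
\chi(P(R_k)\otimes A^l)&=\dim R_k\cdot\chi(A^l)+O(l^{b-2}),\\
\sum_ee\,\chi(\mathcal G_{k,e}\otimes A^l)
&=w_k\,\chi(A^l)+\frac{w_k'\,l^{b-1}}{(b-1)!}+O(l^{b-2}).
\end{align*}
The left sides are computed by Euler characteristics on $P\times_GY$ and on the test
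configuration compactified over $\PP^1$. So they are polynomials in $(k,l)$ of total
degree at most $n+b$ and $n+b+1$, and of degree at most $b$ in $l$. Setting $l=mk$,
we may therefore expand the mean level as a power series in $1/k$ and $1/m$:
\begin{equation}\label{eq:adi}
m_k=\frac{w_k}{k\dim R_k}+\frac b{m\,(A^b)}\,\frac{w_k'}{k^2\dim R_k}+O(m^{-2}).
\end{equation}
If $\DF_Y(f)<0$ for some test function $f$, then the induced configuration has
invariant $\DF_Y(f)+O(1/m)$, and we are done. Otherwise $\DF_Y(N_j)\ge0$ for all
$j$.

Since $P$ is unstable, outside a subset of codimension at least two it has a
reduction to a maximal parabolic subgroup $Q(\xi)$ with slope $\epsilon\xi$, where
$\epsilon>0$. Here $\xi$ lies in a single factor $\fg_j$. Extend the $\xi$-filtration
of $P(R_1)$ to coherent subsheaves on $B$, and take the filtration that it
generates. This agrees with the $\xi$-filtration in codimension one. By
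Lemma~\ref{l:mom},
\[
w_k=0,\qquad
w_k'=-\epsilon|\xi|^2\big(k^2\Sigma_k(N_j)+k\Sigma_k(\Theta_j)\big).
\]
The coefficient of $1/k$ in \eqref{eq:adi} is then
\[
\DF=-\frac{b\,\epsilon|\xi|^2}{m\,(A^b)}
\Big(\DF_Y(N_j)+\frac{\nu(\Theta_j)}{\nu(1)}\Big)+O(m^{-2}),
\]
which is negative for $m\gg0$.
\end{proof}

\section{Uniformisation of associated bundles}\label{s:unif}

We now complete the proofs of Theorems~\ref{A}, \ref{B} and \ref{C}. In this section
$Y$ is smooth, and $\omega_C$ has constant curvature and area one.

\subsection{Constant scalar curvature metrics}\label{s:csck}

If $P$ is polystable, then $X=(\widetilde C\times Y)/\pi_1(C)$, where $\pi_1(C)$ acts
on $Y$ through $K$. For a $K$-invariant K\"ahler form $\omega\in c_1(H)$, the product
$\omega+c\,\omega_C$ descends to a K\"ahler form in $c_1(L)$. A $K$-invariant
function $\varphi$ on $Y$ gives a function $\tilde\varphi$ on $X$.

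Solutions of \eqref{eq:path} on $(Y,\omega)$ with $t<1$ are $K$-invariant, by
uniqueness. Neither side of \eqref{eq:path} changes on taking the product with
$c\,\omega_C$. So if $\varphi$ is such a solution, then $\tilde\varphi$ solves
\eqref{eq:path} on $X$.

\begin{proof}[Proof of Theorem~\ref{B}(ii)]
A cscK metric on $Y$ can be chosen $K$-invariant, by the Matsushima--Lichnerowicz
theorem. If $P$ is polystable, the local product is then cscK.

Conversely, let $(X,L)$ be cscK. Then $P$ is polystable by part (i). Let $u$ be the
potential of a cscK metric on $X$, and let $\varphi_t$ solve \eqref{eq:path} on $Y$
with $0<t<1$. On $X$, the function $\tilde\varphi_t$ minimises
$t\mathcal M+(1-t)\mathcal J$, and $u$ minimises $\mathcal M$. Comparing
$\tilde\varphi_t$ with $u$ and with $0$ gives
\[
\mathcal J(\tilde\varphi_t)\le\mathcal J(u),\qquad\mathcal M(\tilde\varphi_t)\le0 .
\]
The entropy differs from $\mathcal M$ by $O(\mathcal J+1)$, so the entropy of
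$\tilde\varphi_t$ is bounded independently of $t$. With volumes normalised, it equals
the entropy of $\varphi_t$. By Theorem~\ref{t:path} the path on $Y$ continues to
$t=1$, where it gives a cscK metric.
\end{proof}

\begin{lemma}\label{l:almost}
If $P$ is semistable, and \eqref{eq:path} is solvable on $(Y,\omega)$ for all $t<1$,
then $(X,L)$ is K-semistable.
\end{lemma}

\begin{proof}
Degenerate $P$ to a polystable bundle $P_0$. The lifted solutions show that
$(P_0\times_GY,\cH(A))$ is almost cscK. This manifold is the central fibre of a
smooth polarised family whose other fibres are $(X,L)$. A positively curved metric on
the central fibre extends smoothly to the nearby fibres, and
$\int|\Scal-\overline{\Scal}|$ varies continuously. So $(X,L)$ is almost cscK, and
Lemma~\ref{l:don} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(iii)]
If $(Y,H)$ is K-semistable, then \eqref{eq:path} is solvable on $Y$ for all $t<1$, as
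recalled after Theorem~\ref{t:TZ}. So one implication is Lemma~\ref{l:almost}.

Conversely, let $(X,L)$ be K-semistable. Then $P$ is semistable by part (i). By
Section~\ref{s:simple}, every $G$-equivariant test configuration for $(Y,H)$ has
$\DF\ge0$. Now apply Theorem~\ref{t:TZ}.
\end{proof}

\subsection{Extremal metrics}\label{s:ext}

The following perturbation argument is modelled on \cite{LS,ACGT}.

\begin{proof}[Proof of Theorem~\ref{C}(ii)]
Let $P_M$ be a stable Levi reduction with slope $\mu$, equipped with its connection
of curvature $\mu\,\omega_C$. By Calabi's theorem we may assume that the extremal
metric on $Y$ is invariant under a maximal compact subgroup of $\Aut^0(Y,H)$ which
contains the image of $K$. Let $K'$ be the centraliser of $\mu$ in this subgroup. It
contains a maximal torus and the holonomy of the connection.

Let $\omega\in c_1(H)$ be a $K'$-invariant K\"ahler form, and let $h$ be the
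Hamiltonian of $\mu$. For large $c$, minimal coupling gives a K\"ahler form in
$c_1(L)$ with vertical part $\omega$ and horizontal part $(c+h)\omega_C$. Locally over
$C$ this is the construction of \cite{AJL}. With
$\Scal=\tr_\omega\operatorname{Ric}$ and $\Delta=\tr_\omega dd^c$, its scalar
curvature is
\begin{equation}\label{eq:scal}
\Scal(\omega)+\frac{\Scal(\omega_C)-2\Delta h}{c+h}.
\end{equation}
The centre of $K'$ acts on $X$ with the same Hamiltonians as on $Y$. So it suffices to
make \eqref{eq:scal} equal to an affine function $\ell$ of the moment map of this
centre.

At $1/c=0$ the extremal metric on $Y$ is a solution. The linearisation there is
$(\dot\varphi,\dot\ell)\mapsto-\mathcal D^*\mathcal D\dot\varphi-\dot\ell$, where
$\mathcal D^*\mathcal D$ is the Lichnerowicz operator. Since $K'$ contains a maximal
torus, the $K'$-invariant kernel of this self-adjoint operator consists exactly of the
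functions $\dot\ell$. The linearisation is therefore surjective on invariant H\"older
spaces. The implicit function theorem and elliptic regularity give a solution for
$c\gg0$.
\end{proof}

\subsection{Flag bundles}\label{s:flag}

\begin{proof}[Proof of Theorem~\ref{A}]
Every K\"ahler class on $Y$ contains a homogeneous metric, which is cscK. Every line
bundle on $X$ has a power of the form $\cH(A)$, and these span $H^2(X,\mathbb R)$.
Part (ii) follows from Theorem~\ref{B}(i),(ii) and Lemma~\ref{l:almost}, in which we
may take $\varphi_t=0$. Part (iii) follows from Theorem~\ref{C}, because extremal
classes form an open set and rational classes are dense.

For (i), if $P$ is polystable then the local product construction applies to every
K\"ahler class. Conversely, suppose that some class is cscK. By (iii), $P$ has a
stable Levi reduction. Its slope $\mu$ defines a holomorphic vector field on $X$. For
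a polarisation with $R_k=V_{k\lambda}$, the levels $(x,\mu)$ give
\[
m_k=\sum_j\frac{kN_j(\lambda)+\Theta_j(\lambda)}{ck+1-g}\,|\mu_j|^2,
\qquad
\DF=\sum_j\frac{c\,\Theta_j(\lambda)+(g-1)N_j(\lambda)}{c^2}\,|\mu_j|^2 .
\]
By continuity, the second formula computes the normalised Futaki invariant of $\mu$ in
every K\"ahler class $(\lambda,c)$. The inequality $\delta(\lambda,\mu)<c$ holds for
rational classes by \eqref{eq:pos}, and hence on the whole open K\"ahler cone. Also
$\lambda_j\ne0$ for all $j$. Every term with $\mu_j\ne0$ is therefore positive, by
Lemma~\ref{l:ineq}(a) when $g=0$. So $\mu=0$ and $P$ is polystable.
\end{proof}

\section{Projective bundles in genus zero and one}\label{s:proj}

We prove Theorem~\ref{F} by writing down an extremal almost K\"ahler metric. This
strategy is that of \cite[Section 6.3]{ACGT} in rank three and \cite{Ju} in rank
four. What is new is a closed formula which is positive in every rank.

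Let $E=\bigoplus_{i=1}^sE_i$ with $E_i$ stable of rank $r_i$, and put $r=\sum r_i$.
We take $\PP E$ to be the bundle of lines. We may assume that the slopes $\mu(E_i)$
are not all equal. Let
\[
\Delta=\Big\{x\in\mathbb R^s_{\ge0}:\sum x_i=1\Big\},\qquad p=\prod x_i^{r_i-1},
\]
and let $\langle\cdot\rangle$ be the average for the measure $p\,dx$. For
$a\in\mathbb R^s$ put $\hat a=\sum a_ix_i$ and $[a]=\sum r_ia_i$. Products of vectors
are taken componentwise. The Fubini--Study metric corresponds to the tensor
\[
\bH_0(a,b)=\widehat{ab}-\hat a\hat b .
\]
Up to scale, a K\"ahler class is given by a number $c$ such that the function
$cv=\sum_i(c+\mu(E)-\mu(E_i))x_i$ is positive on $\Delta$. Note that
$\langle v\rangle=1$.

\begin{theorem}[{\cite[Corollary A]{Ju}, \cite{JY}}]\label{t:Ju}
The class is extremal if there is a smooth symmetric tensor $\bH$ on $\Delta$ with
the following properties.
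\begin{enumerate}[(1)]
\item Along the facet $x_i=0$ we have $\bH(dx_i,\cdot)=0$ and
$\bH(dx_i,dx_i)=x_i+O(x_i^2)$.
\item $\bH$ is bounded below by a positive multiple of $\bH_0$.
\item The following function, written in affine coordinates on $\Delta$, is affine:
\[
\Scal(\bH)=-\frac1{pv}\sum\partial_i\partial_j(pv\bH_{ij})
+\sum\frac{r_i(r_i-1)}{x_i}+\frac{2(1-g)}{cv}.
\]
\end{enumerate}
\end{theorem}

Our $\bH$ and $\Scal$ are half of those in \cite{Ju}.

\begin{proof}[Proof of Theorem~\ref{F}]
Let $V_a=\bH_0(a,\cdot)$ be the vector field with components $x_i(a_i-\hat a)$. It is
tangent to the facets. Its divergence with respect to $p\,dx$ is
$\Div V_a=[a]-r\hat a$. The Fubini--Study metric has scalar curvature $r(r-1)$, so
\[
\Scal(\bH_0)=r(r-1)+\frac{2r(v-1)}v+\frac{2(1-g)}{cv}=r(r+1)-\frac\kappa v,
\qquad\kappa=2r+\frac{2(g-1)}c .
\]
We have $0\le\kappa\le2r$. This is clear for $g=1$. For $g=0$ the slopes are integers
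which are not all equal, so $rc>1$.

Let $V_aV_b$ denote the symmetric product
$\frac12(V_a\otimes V_b+V_b\otimes V_a)$. Differentiating gives
$\nabla_{V_a}V_b=V_{ab}-\hat aV_b-\hat bV_a$. Modulo affine functions we have
$\Div(\hat aV_b)\equiv-(r+1)\hat a\hat b$, and therefore
\[
\frac1p\sum\partial_i\partial_j\big(p(V_aV_b)_{ij}\big)
=\Div\big((\Div V_a)V_b+\nabla_{V_a}V_b\big)\equiv(r+1)(r+2)\,\hat a\hat b .
\]
Integration by parts shows that the left side is orthogonal to the affine functions.
So it equals $(r+1)(r+2)(\hat a\hat b)^\perp$, where $\perp$ denotes the component
orthogonal to the affine functions.

Write $v=r\hat\alpha$, so that $[\alpha]=1$ and $0<\alpha_i\le1$. Put
\[
\beta_i=\frac{\alpha_i}{1+2\alpha_i},\qquad
b_i=\frac{1+[\beta]}{r+2}-\beta_i,\qquad
u=\frac{2(r+1)(r+2)}{r(1+[\beta])}\,\hat b .
\]
The third moments of the Dirichlet distribution are
\[
r(r+1)(r+2)\langle\hat\alpha\hat b\hat y\rangle
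=[\alpha][b][y]+[\alpha b][y]+[\alpha y][b]+[by][\alpha]+2[\alpha by].
\]
With our choice of $b$ the right side equals $\frac12(1+[\beta])[y]$. Thus
$\langle uv\hat y\rangle=[y]/r=\langle\hat y\rangle$ for all $y$, which means that
$(uv)^\perp=uv-1$. Define
\begin{equation}\label{eq:H}
\bH=\bH_0-\frac{2\kappa}{r(1+[\beta])}\,\frac{V_\alpha V_\beta}{\hat\alpha}.
\end{equation}
Since $V_b=-V_\beta$, we obtain
\[
\Scal(\bH)=r(r+1)-\frac\kappa v-\frac\kappa v(uv)^\perp=r(r+1)-\kappa u .
\]
This proves (3). Property (1) holds because the $i$th components of $V_\alpha$ and
$V_\beta$ are divisible by $x_i$.

For (2), note that $[\beta]\ge\frac13$. So the constant in \eqref{eq:H} lies in
$[0,3]$. Put $\zeta=\alpha+3\beta$. Then
\[
\alpha_i-\frac{\zeta_i^2}4=\frac{\alpha_i(1-\alpha_i^3)}{(1+2\alpha_i)^2}\ge0,
\qquad\text{so}\qquad
\frac14\bH_0(\zeta,\zeta)\le\hat\alpha-\frac14\hat\zeta^2 .
\]
The inequality $3st\le\frac14(s+3t)^2$ and Cauchy--Schwarz now give
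\[
\hat\alpha\,\bH(y,y)\ge\hat\alpha\,\bH_0(y,y)-\frac14\bH_0(\zeta,y)^2
\ge\frac14\hat\zeta^2\,\bH_0(y,y).
\]
Since $\hat\zeta>0$ on $\Delta$, this proves (2).
\end{proof}

\begin{example}[A homogeneous fibre for which Theorem~\ref{F} fails]\label{e:bott}
Let $X=\PP(\cO\oplus A_1)\times_C\PP(\cO\oplus A_2)$ with $\deg A_1=d$ and
$\deg A_2=1$. Choose $L$ so that $\pi_*L^k$ is the sum of line bundles of degree
$3dk+dx_1+x_2$, over the integers $|x_1|\le k$ and $|x_2|\le dk$. Rescale this
rectangle to $[-1,1]^2$ with coordinates $y$, and put $v=1+(y_1+y_2)/3$. Let $T$ be
the fibrewise torus.

For a rational convex piecewise linear function $f(y)$, the invariant $\DF_T$ is a
positive multiple of
\[
\langle fv\rangle_{y_1=\pm1}+\frac1d\langle fv\rangle_{y_2=\pm1}
+\frac{2(1-g)}{3d}\langle f\rangle-\langle\ell fv\rangle .
\]
The brackets are averages over pairs of edges or over the square, and $\ell$ is the
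affine function which makes this vanish for affine $f$. As $d\to\infty$ we find
$\ell\to(69+52y_1+2y_2)/75$. For $f=|y_2|$ the expression tends to
\[
-\tfrac2{225}\big\langle|y_2|\,(y_2^2-\tfrac13)\big\rangle=-\tfrac1{1350}.
\]
For $g\ge1$ the torus $T$ is maximal. For $g=0$ a maximal torus has one more factor.
It comes from an $\mathrm{SL}_2$ which commutes with $T$ and preserves the
filtration, so it does not change the invariant. In every genus, $(X,L)$ is therefore
not extremal for $d\gg0$.
\end{example}

\section{Further directions}

We have not shown that $(X,L)$ is K-polystable when $P$ is polystable and $(Y,H)$ is
merely K-polystable. The example proposed in \cite{Liu} indicates that this cannot be
reduced to the cscK case.

Theorem~\ref{A} decides which flag bundles have an extremal metric, but not which
classes contain one. We do not know whether Theorem~\ref{F} extends to Grassmann
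bundles, or to all flag bundles of a simple group.

Over a base of higher dimension, Theorem~\ref{E} leaves the strictly semistable
bundles open. For projective bundles these are studied in \cite{OS}.

\appendix
\section{Proof of Lemma~\ref{l:ineq}}

Let $\mu^*$ be the dominant conjugate of $-\mu$, so that $\delta=(\lambda,\mu^*)$.

(a) Regard $\lambda$ as a weight and $\mu$ as a coweight. The claim is then
independent of the scale of the form, so we may use the Killing form. Let $\theta$ be
the highest root. Since $(\theta,\mu^*)\ge1$, we have
\[
\delta=2\sum_{\alpha>0}(\lambda,\alpha)(\alpha,\mu^*)\ge2(\lambda,\theta),\qquad
|\lambda|^2=2\sum_{\alpha>0}(\lambda,\alpha)^2\le2(\lambda,\theta)(\lambda,2\rho).
\]

(b) The function $h(u)=(u\lambda,\mu)$ on $K$ satisfies $h\ge-\delta$, by Kostant's
convexity theorem. By \eqref{eq:Phi} its first three moments are $0$,
$N(\lambda)|\mu|^2$ and $0$. Hence
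\[
0\le\int_K(h+\delta)(h-\delta)^2=\delta\big(\delta^2-N(\lambda)|\mu|^2\big).
\]
This proves the claim if $\delta>0$. If $\delta=0$, then $h=0$.

(c) Put $e=1/(r-1)$. For $i\le l$, the cosine of the angle between the $i$th and
$l$th fundamental weights is $\sqrt{i(r-l)/(l(r-i))}\ge e$. Hence
$\delta\ge e|\lambda||\mu|$, which is the first inequality.

For the second we may assume that $m\le0$, by replacing $(\lambda,\mu)$ with
conjugates of $(-\lambda,-\mu)$. We may also scale $\lambda\ne0$ so that its largest
eigenvalue is $1$. The convex hull of $W\lambda$ then contains every permutation of
$(1,-e,\dots,-e)$, so $\delta\ge-rem$. Put $p_q=\tr\lambda^q$. Summing over the
eigenvalues $t$ of $\lambda$ gives
\[
0\le\sum_t(1-t)(t+e)^2=(1-2e)p_2+re^2-p_3 .
\]
Since $p_2\ge re$, it follows that $p_3\le(1-e)p_2=(r-2)e\,p_2$. Therefore
\[
\frac{\Gamma(\lambda)m}{N(\lambda)}=\frac{2r}{r^2-4}\,\frac{p_3}{p_2}\,m
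\ge\frac{2\,rem}{r+2}\ge-\frac{2\delta}{r+2}. \qquad\qed
\]

\end{document}
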